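\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alemma}{Lemma}
\renewcommand{\thealemma}{A.\arabic{alemma}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\bt}{\mathbf t}
\newcommand{\bk}{\mathbf k}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\bq}{\mathbf q}
\newcommand{\by}{\mathbf y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
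\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\sD}{\mathsf D}
\newcommand{\tO}{\widetilde O}
\newcommand{\sym}{\mathrm{sym}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Vortex tubes along Kida filaments]{Vortex tubes with small cross-section along Kida filaments for 3D incompressible Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every properly embedded curve which moves rigidly under the binormal curvature flow is a limit of traveling-rotating vortex tubes solving the 3D incompressible Euler equation, in the whole space or in a coaxial pipe. Results of this kind were known for lines, circles and helices. The remaining filaments have no continuous symmetry, and they include closed curves of every torus knot type. Our solutions are piecewise classical, and their vorticity is a sheet on the surface of the tube. They are obtained from a three-dimensional free boundary problem, which an axial flow in the core makes elliptic. Several tubes in polygonal position are treated as well.
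\end{abstract}

\maketitle

\section{Introduction and main results}

Let $D=B_{R^*}(0)\times\R$ with $0<R^*\le\infty$, so that $D$ is an infinite pipe or the whole space. The velocity $\bv$ and the pressure $P$ of an ideal fluid filling $D$ obey the Euler equation
\begin{equation}\label{euler}
\begin{cases}
\partial_t\bv+\dv(\bv\otimes\bv)+\nabla P=0,\quad \dv\bv=0 &\text{in } D,\\
\bv\cdot\bn=0&\text{on }\partial D.
\end{cases}
\end{equation}
We are interested in flows whose vorticity $\mathbf w=\curl\bv$ is confined to a tube of small radius $\ep$ and circulation $c$. According to the formal computation of Da Rios \cite{DR}, the axis of such a tube follows, in the time variable $\tau=|\ln\ep|t$, the binormal curvature flow
\begin{equation}\label{bcf}
\partial_\tau\gamma=\frac{c}{4\pi}\,\partial_s\gamma\times\partial_{ss}\gamma,\qquad|\partial_s\gamma|=1.
\end{equation}
Jerrard and Seis \cite{JS} justified this law for solutions which are assumed to stay concentrated. The vortex filament conjecture asks whether, given a solution of \eqref{bcf}, there are solutions of \eqref{euler} such that, in the sense of distributions,
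\begin{equation}\label{conv}
\mathbf w_\ep(\cdot,|\ln\ep|^{-1}\tau)\to c\,\boldsymbol\delta_{\gamma(\tau)}\bt_{\gamma(\tau)}\quad\text{as }\ep\to0.
\end{equation}
Here $\boldsymbol\delta_\gamma$ is the length measure on $\gamma$ and $\bt_\gamma$ is the unit tangent.

For circles the answer goes back to Fraenkel \cite{Fr}; see \cite{MS} for rings bounded by a vortex sheet and \cite{GJZ} for general axisymmetric data. Helices were reached by D\'avila, del Pino, Musso and Wei \cite{DDMW}. Cao and Wan \cite{CW} then constructed, in a pipe, traveling-rotating tubes of cross-section $\ep$ around one helix or a polygon of helices. Later work covers helical patches \cite{CW2}, compact cross-sections and clusters in $\R^3$ \cite{AM,AMY}, helical swirl \cite{QW} and the helical initial value problem \cite{DLM}. All these proofs use a one-parameter symmetry group to reduce \eqref{euler} to two dimensions. To our knowledge, \eqref{conv} has not been obtained for any curve other than a line, a circle or a helix. The analogous conjecture for the Gross--Pitaevskii equation was recently proved in \cite{DJMW}, where the problem for \eqref{euler} is listed as open. Knotted vortex tubes do occur in the steady flows of \cite{EP,ELP}. In \cite{EP}, however, the vorticity is not confined to the tubes, and the flows of \cite{ELP} are held in place by a wall or an external sheet.

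Circles and helices are only the simplest traveling-rotating solutions of \eqref{bcf}. The whole family was described by Kida \cite{Ki}. Let $\mathfrak v$ be the plane of vector fields $V(x)=a\,\be_3\times x+b\,\be_3$, and let $e^{tV}$ be the screw motion generated by $V$. By a \emph{Kida filament} we mean a properly embedded curve, closed or not, whose arclength parametrization $\gamma:\R\to\R^3$ satisfies
\begin{equation}\label{kida}
\gamma''=V_0(\gamma)\times\gamma',\qquad V_0=a\,\be_3\times x+b\,\be_3,\quad a\ne0.
\end{equation}
Equation \eqref{kida} says that $\gamma'\times\gamma''$ is the normal part of $V_0$, and it implies that $V_0\cdot\gamma'$ is constant. Hence, up to a shift of $s$,
\[
\gamma(\tau):=e^{c\tau V_0/4\pi}\gamma
\]
solves \eqref{bcf}. Conversely, every rigidly moving solution of \eqref{bcf} satisfies \eqref{kida} in suitable Cartesian coordinates. The condition $a\neq0$ excludes no curve: if the motion is a translation, then the curve is a line, a circle or a helix, and we may add to $V_0$ a rotating screw field tangent to it.

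The purpose of this paper is to prove \eqref{conv} for all Kida filaments. We work in the following class.

\begin{definition}\label{def}
Let $\cV\in\mathfrak v$. A \emph{traveling-rotating vortex tube} of class $C^l$ with velocity $\cV$ is a distributional solution $(\bv,P)$ of \eqref{euler}, transported by the rigid motions $e^{t\cV}$, $t\in\R$, together with an open set $T$ with $C^l$ boundary and $\overline T\subset D$, such that at $t=0$:
\begin{enumerate}
\item in $T$ and in $D\setminus\overline T$, the pair $(\bv,P)$ is $C^l$ up to the boundary and $\curl\bv=0$;
\item $P$ is continuous, and $(\bv-\cV)\cdot\bn=0$ on both sides of $\partial T$.
\end{enumerate}
\end{definition}

Thus the vorticity is carried by the material surface $e^{t\cV}\partial T$, which does not change form. Our first result reads as follows.

\begin{theorem}\label{thm1}
Let $\gamma\subset D$ be any Kida filament, let $c>0$, and let $l\ge1$ be an integer. There is $\ep_0>0$ such that for every $\ep\in(0,\ep_0]$ there exists a traveling-rotating vortex tube $(\bv_\ep,P_\ep,T_\ep)$ of class $C^l$, with velocity $\frac c{4\pi}|\ln\ep|V_\ep$ and $V_\ep\to V_0$, which satisfies \eqref{conv} for all $\tau\in\R$. Moreover:
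\begin{enumerate}
\item The circulation of $\bv_\ep$ around $T_\ep$ equals $c$.
\item There are curves $\Gamma_\ep\to\gamma$ in $C^3_{loc}$ and numbers $o_\ep\to0$ such that
\[
\{\dist(\cdot,\Gamma_\ep)<(1-o_\ep)\ep\}\subset T_\ep\subset\{\dist(\cdot,\Gamma_\ep)<(1+o_\ep)\ep\}.
\]
\item If $\gamma$ is closed, then $T_\ep$ is a solid torus with the knot type of $\gamma$, and $\bv_\ep$ has finite kinetic energy.
\end{enumerate}
\end{theorem}

Let $Q_\phi$ denote the rotation by the angle $\phi$ about the $x_3$-axis. The second result concerns several filaments.

\begin{theorem}\label{thm2}
Let $m\ge2$, and let $\gamma\subset D$ be a Kida filament whose distance to the $x_3$-axis is periodic or constant. Assume that the curves $\gamma^i=Q_{2\pi i/m}\gamma$, $1\le i\le m$, are pairwise disjoint. Then Theorem \ref{thm1} holds with $T_\ep$ a union of $m$ congruent tubes, each satisfying (1)--(3), and with \eqref{conv} replaced by
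\[
\mathbf w_\ep(\cdot,|\ln\ep|^{-1}\tau)\to c\sum_{i=1}^m\boldsymbol\delta_{\gamma^i(\tau)}\bt_{\gamma^i(\tau)}.
\]
\end{theorem}

\begin{corollary}\label{cor}
For every torus knot type there are finite energy traveling-rotating vortex tubes in $\R^3$ whose vorticity is supported on the boundary of an arbitrarily thin solid torus of that type.
\end{corollary}

\begin{remark}
The filaments in \cite[Theorems 1.1 and 1.3]{CW} are those solutions of \eqref{kida} which are helices about the $x_3$-axis. We remove this restriction, at a price in regularity. The solutions of \cite{CW} are classical, whereas ours have a tangential jump across $\partial T_\ep$. We do not know whether a general Kida filament admits a smooth core. Solutions of \eqref{bcf} which change their shape are not treated here.
\end{remark}

Without symmetry there is no stream function, and the unknown is the surface $\partial T$. We let the fluid in the core run along the tube, while the outer fluid turns around it. The two velocities are then transversal, and the free boundary problem is elliptic. Three difficulties remain. First, the symbol of the linearized problem vanishes on bending waves of length comparable to $\ep$, and the resulting spectral gap is no larger than the perturbations due to curvature and sliding. We deal with curvature by parity, with sliding by a change of phase, and we tune the radius of the tube to stay in the gap. Second, long bending waves lead to a nonlocal equation for the core curve. Third, that equation has to be nondegenerate. We show that this is the case for every periodic Kida filament, once $V$ is allowed to vary.

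Some ingredients have precedents. Free boundary formulations for rigidly moving sheets are used in \cite{MS,GNS}. The symbol \eqref{sigma} is the classical one for a sharp-boundary pinch \cite{Ta}, and filaments with axial flow were studied formally in \cite{MoS}. Avoiding resonances by the choice of the small scale is an idea of \cite{MM,MP}. A corrected core curve solving a nonlocal equation also appears in \cite{DJMW}.

In Section 2 we formulate the free boundary problem and state the result on which the others rest, Theorem \ref{thm3}. Section 3 introduces the approximate solutions, and Section 4 expands the pressure jump and inverts its linear part. Theorem \ref{thm3} is proved in Section 5, and the results above in Section 6. Three auxiliary lemmas are collected in the Appendix.

\section{Traveling-rotating solutions and a free boundary model}

We first list the solutions of \eqref{kida}. Put $\varrho=\gamma_1^2+\gamma_2^2$, $w_1=\gamma_3'$ and $w_2=\gamma_1\gamma_2'-\gamma_2\gamma_1'$. By \eqref{kida} there are constants $c_1,c_2$ such that
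\begin{equation}\label{int}
w_1=c_1-\tfrac a2\varrho,\qquad w_2=c_2+\tfrac b2\varrho,\qquad
\tfrac14\varrho'^2=p(\varrho):=\varrho(1-w_1^2)-w_2^2,
\end{equation}
and $\varrho''=2p'(\varrho)$. The cubic $p$ has leading coefficient $-a^2/4$, and $p(0)\le0$. So if $\varrho$ is not constant, $p$ has real roots $\varrho_3\le0\le\varrho_1<\varrho_2$. There are four cases:
\begin{enumerate}
\item[(a)] $\varrho$ is a positive constant (circles and helices);
\item[(b)] $\varrho_3<\varrho_1$, and $\varrho$ oscillates periodically between $\varrho_1$ and $\varrho_2$;
\item[(c)] $\varrho_3=\varrho_1=0$, and $\varrho\to0$ as $s\to\pm\infty$ (the solitons of \cite{Ha});
\item[(d)] $\varrho\equiv0$ (the axis).
\end{enumerate}
After a screw motion and a shift of $s$, we may assume that $\varrho$ is maximal at $s=0$ and that $\gamma(0)=(\sqrt{\varrho(0)},0,0)$. Uniqueness for \eqref{kida} then gives
\[
\gamma(-s)=\iota\gamma(s),\qquad\iota(x_1,x_2,x_3):=(x_1,-x_2,-x_3).
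\]

Except in Section 6, we consider only (a) and (b). In these cases $\gamma(s+L)=\cH\gamma(s)$ for some $L>0$ and some screw motion $\cH$ about the $x_3$-axis, whose linear part we call $Q$. In case (b), $L$ is the least period of $\varrho$. In case (a), $L$ is a small number fixed in Lemma \ref{lemA3}, which divides the length if $\gamma$ is a circle.

Let $m\ge1$ be such that the curves $Q_{2\pi i/m}\gamma$, $1\le i\le m$, are disjoint, and let $\cG$ be the discrete group generated by $\cH$ and $Q_{2\pi/m}$. It acts freely on the union of these curves, and the quotient is a circle of length $L$. All sets, functions and fields in $D$ will be $\cG$-invariant, and energies are computed on a fundamental domain.

Let $\Gamma$ be a curve near $\gamma$ with $\Gamma(s+L)=\cH\Gamma(s)$, and let $\cC_\Gamma$ be the union of its $m$ rotated copies. Define
\begin{equation}\label{BS}
\mathbf B_\Gamma=\mathbf B^0_\Gamma+\nabla\psi_\Gamma,\qquad
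\mathbf B_\Gamma^0(x)=\frac12\int_{\cC_\Gamma}\frac{dx'\times(x-x')}{|x-x'|^3}.
\end{equation}
Here $\psi_\Gamma=0$ if $D=\R^3$. Otherwise $\psi_\Gamma$ is the harmonic function of finite energy with $\partial_\bn\psi_\Gamma=-\mathbf B^0_\Gamma\cdot\bn$ on $\partial D$. It exists by the Riesz theorem, since this datum has integral zero, and either $\overline D/\cG$ is compact or the datum is $O(|x_3|^{-2})$. By interior estimates, $\nabla\psi_\Gamma$ is bounded in every $C^j$ near $\gamma$, and depends in a Lipschitz way on $\Gamma\in C^1$. We have $\dv\mathbf B_\Gamma=0$ and $\curl\mathbf B_\Gamma=2\pi\boldsymbol\delta_{\cC_\Gamma}\bt$ in $D$.

The change $\bv\mapsto\frac c{2\pi}\bv(x,\frac{c}{2\pi}t)$ reduces everything to $c=2\pi$. Put $\lambda=|\ln\ep|$ and $\cV=\frac\lambda2V$ with $V\in\mathfrak v$. We look for $T$, a field $\bv^-$ in $T$ and a field $\bv^+$ in $D\setminus\overline T$ such that
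\begin{equation}\label{fb}
\begin{cases}
\dv\bv^\pm=0,\quad\curl\bv^\pm=0,\\
(\bv^\pm-\cV)\cdot\bn=0\ \text{ on }\partial T,\qquad\bv^+\cdot\bn=0\ \text{ on }\partial D,\\
|\bv^+-\cV|=|\bv^--\cV|\ \text{ on }\partial T.
\end{cases}
\end{equation}
A solution of \eqref{fb} gives a traveling-rotating vortex tube. Indeed, set $P=\frac12|\cV|^2-\frac12|\bv-\cV|^2$ and transport $(\bv,P)$ by $e^{t\cV}$. Since $\nabla\bv$ is symmetric and $\nabla\cV$ is skew, on each side we have
\[
\partial_t\bv=-(\cV\cdot\nabla)\bv+(\bv\cdot\nabla)\cV=-\nabla(\cV\cdot\bv)=-(\bv\cdot\nabla)\bv-\nabla P.
\]
The interface moves with the normal velocity of the fluid and $P$ is continuous, so no surface terms appear in the weak formulation.

\begin{theorem}\label{thm3}
Let $\gamma\subset D$ be a Kida filament of type (a) or (b), let $m$ be as above, and let $N\ge5$ be an integer. For every small $\ep$ there are a curve $\Gamma$, a field $V\in\mathfrak v$, a number $\delta$ and a solution of \eqref{fb} of class $C^{N-2}$ with the following properties.
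\begin{enumerate}
\item $\|\Gamma-\gamma\|_{C^3}+|V-V_0|+|\delta/\ep-1|\le C/\lambda$.
\item $\partial T$ is a normal graph over $\cC_\Gamma$, with radius $\delta(1+h)$ and $|h|\le\ep^{2/3}$.
\item $\bv^+-\mathbf B_\Gamma$ is the gradient of a function of finite energy, and $\bv-\mathbf B_\Gamma\to0$ in $L^1_{loc}$ as $\ep\to0$.
\end{enumerate}
\end{theorem}

\section{Approximate solutions}

Constants $C$ and $c_0$ are positive and independent of $\ep$. We write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le C\lambda^CY$. The symbol $O$ never hides a power of $\lambda$. We put $\langle\cdot\rangle=(1+|\cdot|^2)^{1/2}$, and we fix an even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. A symbol and its Fourier multiplier are denoted by the same letter.

We begin with the core curve. Consider vector fields $\xi(s)$ with $\xi(s+L)=Q\xi(s)$. They have Fourier series $\sum\hat\xi(\omega)e^{i\omega s}$, with $\omega$ in at most three translates of $\frac{2\pi}L\Z$. Let $\cW^j$ be the space of those for which $\sum\langle\omega\rangle^j|\hat\xi(\omega)|$ is finite, with this sum as norm. Let $\cW^j_\sym$ be the subspace on which $\xi(-s)=\iota\xi(s)$. Products are bounded in these norms, $\cW^j\subset C^j$, and by the Cauchy--Schwarz inequality
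\begin{equation}\label{interp}
\|\xi\|_{\cW^1}\le C\|\xi\|_{H^1(0,L)}^{1/2}\|\xi\|_{H^2(0,L)}^{1/2}.
\end{equation}
Let $\Pi$ be the projection on the frequencies $|\omega|\le\ep^{-0.98}$. We call $(\Gamma,V,\delta)$ \emph{admissible} if, for a fixed constant $C_0$,
\begin{equation}\label{adm}
\Gamma-\gamma\in\Pi\cW^3_\sym,\qquad\|\Gamma-\gamma\|_{\cW^3}+|V-V_0|+|\delta/\ep-1|\le C_0/\lambda.
\end{equation}
In that case $|(\ep\partial_s)^j\Gamma'''|\le C_j$ for all $j$. A function or field $g(s)$ is called \emph{slow} if
\[
|g|+|(\ep\partial_s)^jg'|\lesssim1\quad\text{for every }j\ge0.
\]
The fields $\Gamma'$ and $\Gamma''$ are slow, and so are products of slow functions. The notion does not change if $s$ is replaced by the arclength of $\Gamma$.

Define the regularized self-induced velocity
\[
\mathbf I_\Gamma(s)=\int_{\cC_\Gamma}\frac{dx'\times(\Gamma(s)-x')}{(|\Gamma(s)-x'|^2+\ep^2)^{3/2}}.
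\]

\begin{lemma}\label{lemI}
There is a real even symbol $M=O(\lambda)$, with $M(\omega)=\lambda-\ln\langle\omega\rangle+O(1)$ for $|\omega|\le1/\ep$, such that
\[
\mathbf I_\Gamma=|\Gamma'|^{-3}\,\Gamma'\times M\Gamma''+\mathbf R_\Gamma.
\]
The map $\Gamma\mapsto\mathbf R_\Gamma$ is bounded and Lipschitz from a fixed $\cW^3$-neighborhood of $\gamma$ into $\cW^1$, uniformly in $\ep$. If \eqref{adm} holds, then $M\Gamma''$ and $\mathbf R_\Gamma$ are slow.
\end{lemma}

\begin{proof}
Write $x'=\Gamma(s+u)$, with $|u|$ at most half the period if $\Gamma$ is closed, and fix a small $u_0>0$. For $|u|\ge u_0$, and likewise on the other components, $|\Gamma(s)-x'|\ge c_0\langle u\rangle$. This part of the integral is therefore slow, and it is bounded and Lipschitz from $C^3$ into $C^2\subset\cW^1$.

For $|u|\le u_0$ put $\mathbf a_u=\int_0^1\Gamma'(s+tu)\,dt$ and $\mathbf b_u=\int_0^1t\,\Gamma''(s+tu)\,dt$. Then $\Gamma(s+u)-\Gamma(s)=u\mathbf a_u$ and $\Gamma'(s+u)=\mathbf a_u+u\mathbf b_u$. Hence the remaining part equals
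\[
\int_{-u_0}^{u_0}\frac{u^2}{(u^2+\ep^2)^{3/2}}\,G(\mathbf a_u,\vartheta)\times\mathbf b_u\,du,\qquad
G(\mathbf a,\vartheta)=\frac{\mathbf a}{(\vartheta|\mathbf a|^2+1-\vartheta)^{3/2}},
\]
where $\vartheta=u^2/(u^2+\ep^2)$. The difference $G(\mathbf a_u,1)-G(\Gamma',1)$ is $O(|u|)$ in $C^1$ and $O(1)$ in $C^2$. By \eqref{interp},
\[
\|G(\mathbf a_u,\vartheta)-G(\Gamma',1)\|_{\cW^1}\le C(|u|^{1/2}+1-\vartheta).
\]
The derivative of this difference with respect to $\Gamma\in C^3$ obeys the same bound, and $\|\mathbf b_u\|_{\cW^1}\le\|\Gamma''\|_{\cW^1}$. The function $|u|^{1/2}+1-\vartheta$ has bounded integral against the kernel. We thus obtain the decomposition, with
\[
M(\omega)=\int_{-u_0}^{u_0}\frac{u^2}{(u^2+\ep^2)^{3/2}}\int_0^1t\cos(\omega tu)\,dt\,du.
\]
The inner integral is $\frac12+O(\omega^2u^2)$, and it is also $O(|\omega u|^{-1})$. Splitting at $|u|=u_0/\langle\omega\rangle$ gives the expansion of $M$. The last assertion holds because $\mathbf a_u,\mathbf b_u$ are slow uniformly in $u$ and the kernel has mass $O(\lambda)$.
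\end{proof}

From now on $(\Gamma,V,\delta)$ is admissible. Let $\bar s$ be the arclength on $\Gamma$ measured from $\Gamma(0)$, let $L_\Gamma$ be the length of one period, and put $z=\bar s/\delta$ and $\ell=L_\Gamma/\delta$. Let $\bt$ be the unit tangent and $\bk=\partial_{\bar s}\bt$. Let $\boldsymbol\nu$ be the normal field which is parallel for the normal connection and equals $\be_1$ at $\bar s=0$. Put
\[
\be_r=\cos\theta\,\boldsymbol\nu+\sin\theta\,\bt\times\boldsymbol\nu,\qquad\be_\theta=\bt\times\be_r,\qquad\by=r\be_r.
\]
The subscripts $r,\theta,z$ denote components along $\be_r,\be_\theta,\bt$. In the coordinates $x=\Gamma+\delta\by$, the Euclidean metric is
\[
\delta^2\big(dr^2+r^2d\theta^2+(1-\delta rk_r)^2dz^2\big).
\]
They are valid for $r<2R$, where $R=r_0/\delta$ and $r_0$ is small and fixed. Invariant functions satisfy $u(r,\theta,z+\ell)=u(r,\theta+\Theta,z)$, where the holonomy angle $\Theta$ is a bounded Lipschitz function of $\Gamma\in C^2$. The map $\iota$ acts by $(\theta,z)\mapsto(-\theta,-z)$.

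Our approximation of the rescaled relative velocity outside the tube is $U^0=\delta(\mathbf B_\Gamma-\cV)$. Define the slow field
\begin{equation}\label{q}
\bq=\tfrac12\Big(\mathbf I_\Gamma+\ln\frac\ep\delta\;\bt\times\bk-\lambda V(\Gamma)\Big)+\nabla\psi_\Gamma(\Gamma).
\end{equation}
Note that $q_z$ does not depend on $\delta$.

\begin{lemma}\label{lemU0}
For $\frac12\le r\le2$,
\[
U^0=\Big(\frac1r+\frac\delta2k_r\Big)\be_\theta-\frac\delta2\ln r\;\bt\times\bk+\delta\bq+\tO(\ep^2).
\]
All derivatives of the remainder in $r,\theta,z$ are $\tO(\ep^2)$ as well.
\end{lemma}

\begin{proof}
In this proof $\Gamma$ is parametrized by $\bar s$. Put $d=\Gamma(\bar s+u)-\Gamma(\bar s)$ and $\bt_u=\bt(\bar s+u)$. The integrand in \eqref{BS} is $(\delta\bt_u\times\by+d\times\bt_u)|\delta\by-d|^{-3}$. For $|u|\ge u_0$, and on the other components, it differs from the integrand of $\mathbf I_\Gamma$ by $O(\ep\langle u\rangle^{-3})$. For $|u|\le u_0$, Taylor's formula gives
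\begin{gather*}
\bt_u=\bt+u\bk+O(u^2),\qquad\by\cdot d=\tfrac12rk_ru^2+O(|u|^3),\\
|d|^2=u^2+O(u^4),\qquad d\times\bt_u=\tfrac12u^2\,\bt\times\bk+O(|u|^3).
\end{gather*}
Each remainder is a power of $u$ times an average of products of $\by,\Gamma',\Gamma'',\Gamma'''$. So these estimates, and those derived from them, may be differentiated in $r,\theta,z$. With $\varpi=u^2+\delta^2r^2$ we get
\begin{align*}
|\delta\by-d|^{-3}&=\varpi^{-3/2}+\tfrac32\delta rk_ru^2\varpi^{-5/2}+O(\varpi^{-1/2}),\\
|\delta\by-d|^{-3}-(|d|^2+\ep^2)^{-3/2}&=\varpi^{-3/2}-(u^2+\ep^2)^{-3/2}+O(\ep\varpi^{-3/2}).
\end{align*}
Multiply the first line by $\delta\bt_u\times\by$ and the second by $d\times\bt_u$, and integrate. Terms odd in $u$ drop out. Over $\R$, the functions $\varpi^{-3/2}$, $u^2\varpi^{-5/2}$ and $u^2(\varpi^{-3/2}-(u^2+\ep^2)^{-3/2})$ have integrals $2(\delta r)^{-2}$, $\frac23(\delta r)^{-2}$ and $2\ln\frac{\ep}{\delta r}$. Therefore
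\[
\delta\mathbf B^0_\Gamma=\Big(\frac1r+\frac\delta2k_r\Big)\be_\theta+\frac\delta2\Big(\mathbf I_\Gamma+\ln\frac{\ep}{\delta r}\;\bt\times\bk\Big)+O(\ep^2\lambda).
\]
Finally, evaluating $\delta(\nabla\psi_\Gamma-\cV)$ on the curve instead of at $x$ costs $O(\ep^2\lambda)$.
\end{proof}

Next we deform the torus $\Sigma=\{r=1\}$. A function on $\Sigma$ is a series $u=\sum\hat u(n,\kappa)e^{i(n\theta+\kappa z)}$ over $n\in\Z$ and $\kappa\ell\in n\Theta+2\pi\Z$. Put
\[
\|u\|_j^2=\sum\langle n,\kappa\rangle^{2j}|\hat u|^2,\qquad|u|_j=\sum\langle n,\kappa\rangle^j|\hat u|,\qquad\|u\|_*=\|u\|_{N-1/2}.
\]
The same notation is used for series in $z$ alone. Accordingly, \emph{all integrals in the rescaled variables are taken modulo $\cG$ and divided by $2\pi\ell$}. Since $\sum\langle n,\kappa\rangle^{1-2N}\le C/\ep$,
\begin{equation}\label{prod}
\|uv\|_*\le C|u|_N\|v\|_*,\qquad\|uv\|_*\le C\ep^{-1/2}\|u\|_*\|v\|_*.
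\end{equation}
Let $\Pi_1$ be the projection on the modes $n=\pm1$. We say that $u$ is
\begin{itemize}
\item of \emph{first order} if $u=\Pi_1u$ and $|u|_j\lesssim\ep^{0.7}$ for all $j$;
\item of \emph{second order} if $\|u\|_*\lesssim\ep^{1.3}$;
\item \emph{negligible}, written $u\equiv0$, if $\|u\|_*\lesssim\ep^{1.4}$ and $\|\Pi_1u\|_0\lesssim\ep^2$.
\end{itemize}
A sum of functions of first and second order is called \emph{small}. Slow functions satisfy $|g|_j\lesssim1$ by Lemma \ref{lemA2}. Hence $\delta k_r,\delta k_\theta,\delta q_r,\delta q_\theta$ are of first order, and $|\delta q_z|_j\lesssim\ep$.

A product of two functions of first order contains only the modes $n=0,\pm2$. Together with \eqref{prod}, this gives the following rule.
\begin{enumerate}
\item[(R)] In a convergent power series in small functions and $\delta q_z$, the part of degree at least two is negligible, except for the products of $\delta q_z$ with one function of first order. These products are of second order.
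\end{enumerate}

We consider deformations
\begin{equation}\label{h}
h=h_1+h_2,\qquad h_1\text{ of first order},\qquad\|h_2\|_{N+1/2}\lesssim\ep^{1.3},
\end{equation}
and the tube $T=\{r<1+h\}$. Extend $h$ to a function $\tilde h$ of $(r,\theta,z)$ by multiplying each mode by $\chi(4\langle n,\kappa\rangle(r-1))$. Then $\|\tilde h_1\|_{C^{N+1}}\lesssim\ep^{0.7}$ and $\|\tilde h_2\|_{H^{N+1}}\lesssim\ep^{1.3}$. In particular, the usual $H^{N+1}$ norm of $\tilde h_2$ on any unit ball is $\tO(\ep^{0.8})$.

The map $\Phi=\delta^{-1}\Gamma+(1+\tilde h)\by$ sends $\{r<1\}$ onto $\delta^{-1}T$. On its domain we use the flat metric $dr^2+r^2d\theta^2+dz^2$, with axial unit vector $\be_z$. Put $A=\det D\Phi\,(D\Phi^tD\Phi)^{-1}$. This matrix is an analytic function of $\delta rk_r$, $\tilde h$ and $\nabla(\tilde h\by)$. In $\{r<3\}$, multiplication by $A-I$ has norm $\tO(\ep^{0.7})$ on $H^N$, both globally and on unit balls. Call a function or field \emph{even} or \emph{odd} according to its behavior under the rotation $\theta\mapsto\theta+\pi$. In $\{r<2R\}$ we have
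\begin{equation}\label{A}
\begin{gathered}
A=I+A_1+A_2,\qquad|A-I|\lesssim\ep^{0.7}r,\\
|A_2|\lesssim\ep^{1.4}r^2+|\tilde h_2|+|\nabla\tilde h_2|,
\end{gathered}
\end{equation}
where $A_1$ is linear in $\tilde h_1$ and $\delta rk_r$, and so reverses parity. Also $A$ is uniformly elliptic there, because $r_0$ is small.

Let $\Omega=\delta^{-1}(D\setminus\overline T)$ and $\mathfrak a(\varphi,\phi)=\int_\Omega\nabla\varphi\cdot\nabla\phi$. Near the tube we identify functions on $\Omega$ with their pullbacks by $\Phi$. We claim that
\begin{equation}\label{trace}
\inf_{t\in\R}\|\phi|_\Sigma-t\|_0^2\le C\lambda\,\mathfrak a(\phi,\phi).
\end{equation}
Indeed, $\{R<r<2R\}$ is the dilation by $1/\delta$ of a domain of bounded geometry. Poincar\'e's inequality on it yields $t$ and $r'\in(R,2R)$ with $\|\phi(r',\cdot)-t\|_0^2\le C\mathfrak a(\phi,\phi)$. Then \eqref{trace} follows from $|\phi(r')-\phi(1)|^2\le\ln r'\int_1^{r'}|\partial_r\phi|^2r\,dr$.

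By \eqref{trace}, for every $g$ of mean zero on $\Sigma$ there is a function $\varphi[g]$ of finite energy, unique up to a constant, with
\[
\mathfrak a(\varphi[g],\phi)=(g,\phi):=\int_\Sigma g\phi\,d\theta\,dz\quad\text{for all }\phi\text{ of finite energy}.
\]
Let $g^0\,d\theta\,dz$ be the flux element of $U^0$ out of $\delta^{-1}T$. It has mean zero, since $U^0$ is divergence free. We set
\[
U^+=U^0+\nabla\varphi[g^0]\quad\text{in }\Omega.
\]
In $\delta^{-1}T$, let $U^-$ be the divergence free field which is tangent to the boundary, has flux $\pi$ along the tube, and is such that $U^-+\delta\cV$ is curl free (see Lemma \ref{lemin}). The fields $\bv^\pm=\delta^{-1}U^\pm+\cV$ satisfy the first two lines of \eqref{fb}. It remains to solve
\begin{equation}\label{F}
F:=\tfrac12\big(|U^+|^2-|U^-|^2\big)\circ\Phi=0\quad\text{on }\Sigma.
\end{equation}
The map $\iota$ reverses both $\mathbf B_\Gamma$ and $\cV$. Hence, by uniqueness, $F$ is $\iota$-invariant whenever $h$ is.

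\section{The reduction}

The Dirichlet-to-Neumann symbols outside and inside the straight cylinder are
\[
\Lambda^+(n,\kappa)=-\frac{|\kappa|K_n'(|\kappa|)}{K_n(|\kappa|)},\qquad\Lambda^-(n,\kappa)=\frac{|\kappa|I_n'(|\kappa|)}{I_n(|\kappa|)},
\]
where $I_n,K_n$ are the modified Bessel functions. Define
\begin{equation}\label{sigma}
\sigma=\frac{n^2}{\Lambda^+}+\frac{\kappa^2}{\Lambda^-}-1,\qquad\Xi=\frac{2n\kappa}{\Lambda^+},
\end{equation}
with values at $\kappa=0$ given by continuity. Write $\sigma_1,\Xi_1$ for the restrictions to $n=1$. The properties of these symbols are listed in Lemma \ref{lemA1}.

We first compare the outer problem with the straight one. Put $\nabla_\Sigma=(\partial_\theta,\partial_z)$.

\begin{lemma}\label{lemout}
Assume \eqref{adm} and \eqref{h}.
\begin{enumerate}
\item If $g$ has mean zero, then $\|\nabla_\Sigma\varphi[g]\|_*\lesssim\|g\|_*$.
\item If $g$ has no modes with $n=0$, then $e[g]:=\varphi[g]|_\Sigma-(\Lambda^+)^{-1}g$ satisfies
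\[
\|\nabla_\Sigma e[g]\|_*\lesssim\ep^{0.7}\|g\|_*,\qquad\inf_t\|e[g]-t\|_0\lesssim\ep^{0.7}\|g\|_0.
\]
\item If $g=\Pi_1g$, then $\|\Pi_1e[g]\|_0\lesssim\ep^{1.3}|g|_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\dv(A\nabla\phi+\mathbf b)=0$ in $\{1<r<3\}$ and $-(A\nabla\phi+\mathbf b)\cdot\be_r=g$ on $\Sigma$. Summing the local regularity estimates for the Neumann problem over pieces of unit length, we get
\begin{equation}\label{reg}
\|\nabla_\Sigma\phi\|_*\le C\big(\|g\|_*+\|\mathbf b\|_{H^N(1<r<3)}+\|\nabla\phi\|_{L^2(1<r<3)}\big).
\end{equation}
Part (1) follows from \eqref{trace} and \eqref{reg}.

For (2), let $\varphi^0$ be the decaying harmonic function of the flat metric in $\{r>1\}$ with $-\partial_r\varphi^0=g$ on $\Sigma$. Its trace is $(\Lambda^+)^{-1}g$, and its energy is at most $\|g\|_0^2$. By the maximum principle, each mode decays at least as fast as $1/r$. Hence $\|\varphi^0\|_{L^2(1<r<4R)}\lesssim\|g\|_0$. Caccioppoli's inequality on dyadic shells then gives
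\begin{equation}\label{weight}
\|\varphi^0\|_{L^2(1<r<2R)}+\|r\nabla\varphi^0\|_{L^2(1<r<2R)}\lesssim\|g\|_0.
\end{equation}
Let $\chi_R=\chi(r/R)$, and let $\bar\phi$ denote the average of $\phi$ in $\theta$. Since $(g,\phi)=\int\nabla\varphi^0\cdot\nabla(\chi_R\phi)$ in the flat metric,
\begin{multline*}
\mathfrak a(\varphi[g]-\chi_R\varphi^0,\phi)\\
=\int\Big((\phi-\bar\phi)\nabla\varphi^0\cdot\nabla\chi_R-\varphi^0\nabla\chi_R\cdot\nabla\phi-(A-I)\nabla(\chi_R\varphi^0)\cdot\nabla\phi\Big).
\end{multline*}
We have $|\nabla\chi_R|\le C\ep$ and $\|(\phi-\bar\phi)/r\|_{L^2}\le\|\nabla\phi\|_{L^2}$. So \eqref{A} and \eqref{weight} imply
\begin{equation}\label{en}
\|\nabla(\varphi[g]-\chi_R\varphi^0)\|_{L^2(\Omega)}\lesssim\ep^{0.7}\|g\|_0.
\end{equation}
Now (2) follows from \eqref{trace}, and from \eqref{reg} applied to $\varphi[g]-\varphi^0$ with $\mathbf b=(A-I)\nabla\varphi^0$ and zero boundary datum.

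For (3), take a real $g'=\Pi_1g'$, and let $\varphi^1$ be its flat solution. By symmetry of $\mathfrak a$,
\begin{multline*}
(g',\varphi[g])=(g',\varphi^0)+(g,\varphi^1)-\mathfrak a(\chi_R\varphi^0,\chi_R\varphi^1)\\
+\mathfrak a(\varphi[g]-\chi_R\varphi^0,\varphi[g']-\chi_R\varphi^1).
\end{multline*}
The last term is $\tO(\ep^{1.4})\|g\|_0\|g'\|_0$ by \eqref{en}. Both $\varphi^0$ and $\varphi^1$ are odd, so $A_1$ does not contribute to the third term. Integrating by parts, we find
\[
\mathfrak a(\chi_R\varphi^0,\chi_R\varphi^1)=(g,\varphi^1)+\int|\nabla\chi_R|^2\varphi^0\varphi^1+\int A_2\nabla(\chi_R\varphi^0)\cdot\nabla(\chi_R\varphi^1).
\]
The radial profile of each mode is convex and decreasing, so $|\nabla\varphi^0|\le C|g|_0$. By \eqref{A} and \eqref{weight}, the two integrals are $\tO(\ep^{1.3})|g|_0\|g'\|_0$. This proves (3).
\end{proof}

Let $\alpha^\pm_\theta=U^\pm\cdot\partial_\theta\Phi$ and $\alpha_z^\pm=U^\pm\cdot\partial_z\Phi$ on $\Sigma$.

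\begin{lemma}\label{lemin}
Assume \eqref{adm} and \eqref{h}. Then $U^-$ exists, is unique and belongs to $H^N$, and $|U^-|\le C$. Moreover
\[
\alpha^-_\theta\equiv-\frac{n\kappa}{\Lambda^-}h,\qquad\alpha_z^-\equiv1-\frac{\kappa^2}{\Lambda^-}h.
\]
\end{lemma}

\begin{proof}
In the flat cylinder $\{r<1\}$, let $\mathbb P$ be the $L^2$ projection on the fields which are divergence free, tangent to $\Sigma$ and of zero axial flux. Its kernel consists of the curl free fields, and it preserves parity. If $\mathbf u=\mathbb P\mathbf u$, then $\|\nabla\mathbf u\|_{L^2}\le\|\curl\mathbf u\|_{L^2}$, because the cylinder is convex. Also $\|\mathbf u\|_{L^2}\le C\|\nabla\mathbf u\|_{L^2}$, by Poincar\'e's inequality on each cross-section. Local regularity now gives, uniformly in $\ep$,
\begin{equation}\label{P}
\|\mathbb P\mathbf b\|_{H^N}\le C\|\curl\mathbf b\|_{H^{N-1}}.
\end{equation}

Put $\boldsymbol\alpha=D\Phi^t\,U^-\circ\Phi$, $\mathbf b=-\delta D\Phi^t\,\cV(\delta\Phi)$ and $B=A^{-1}-I$. The conditions on $U^-$ say that $A\boldsymbol\alpha=\be_z+\mathbf u$ with $\mathbf u=\mathbb P\mathbf u$, and that $\mathbb P\boldsymbol\alpha=\mathbb P\mathbf b$. Equivalently,
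\[
\mathbf u=\mathbb P\mathbf b-\mathbb P(B\be_z)-\mathbb P(B\mathbf u).
\]
The right side is a contraction in $L^2$ and in $H^N$, so there is a unique solution. In the rescaled variables the curl of $\delta\cV$ is $O(\ep^2\lambda)$. Hence $\mathbb P\mathbf b=\tO(\ep^2)$ in $H^N$, by \eqref{P}.

Write $B=B_1+B_2+B_3$. Here $B_1$ is linear in $\tilde h_1$ and $\delta rk_r$, $B_2$ is linear in $\tilde h_2$, and $B_3$ contains the terms of higher degree. Then $\mathbf u=-\mathbb P(B_1\be_z)+\tO(\ep^{1.3})$ in $H^N$, and the first term is odd and $\tO(\ep^{0.7})$. In particular $\sup|\mathbf u|\lesssim\ep^{0.2}$. As in (R), the field $B\mathbf u+B_3\be_z$ is the sum of an even field which is $\tO(\ep^{1.4})$ and a field which is $\tO(\ep^2)$, both in $H^N$. Up to terms of this kind, whose traces are negligible,
\[
\boldsymbol\alpha=\be_z+(I-\mathbb P)(B_1+B_2)\be_z.
\]
With $\boldsymbol\xi=\tilde hr\be_r$, linearizing $A$ gives
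\[
(B_1+B_2)\be_z=\big(\partial_z\boldsymbol\xi-(\dv\boldsymbol\xi)\be_z\big)-\delta rk_r\be_z.
\]
The last field is tangent to $\Sigma$ and has modes $n=\pm1$. Its divergence is $\tO(\ep^2)$ with all derivatives, since $\bk$ is slow. So its image under $I-\mathbb P$ is $\tO(\ep^2)$. The field in parentheses is divergence free, with normal trace $\partial_zh$ and axial flux $-\int_0^{2\pi}h\,d\theta$. Its image is therefore $\nabla\phi-2\hat h(0,0)\be_z$, where $\phi$ is harmonic and $\partial_r\phi=\partial_zh$ on $\Sigma$. Since $\kappa^2/\Lambda^-(0,\kappa)\to2$ as $\kappa\to0$, the lemma follows.
\end{proof}

\begin{proposition}\label{propF}
Assume \eqref{adm} and \eqref{h}. Then
\[
F\equiv\delta\big(2\bq\times\bt-\tfrac12\bk\big)\cdot\be_r+\sigma h+\delta q_z\,\Xi h_1.
\]
\end{proposition}

\begin{proof}
Put $J=1-\delta(1+h)k_r$. On $\Sigma$ we have $\partial_\theta\Phi=(1+h)\be_\theta+\partial_\theta h\,\be_r$ and $\partial_z\Phi=J\bt+\partial_zh\,\be_r$. Therefore
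\[
g^0=(1+h)JU^0_r-J\,\partial_\theta h\,U^0_\theta-(1+h)\,\partial_zh\,U_z^0,
\]
with $U^0$ evaluated at $r=1+h$. The remainder in Lemma \ref{lemU0} stays $\tO(\ep^2)$ in $\|\cdot\|_*$ after this substitution, because $h$ is bounded in $H^N$ on unit pieces. By (R), $g^0=g_1+g_2+g_3$, where
\[
g_1=\delta q_r-\partial_\theta h_1,\qquad g_2=-\partial_\theta h_2-\delta q_z\partial_zh_1,\qquad g_3\equiv0.
\]
Here $g_1$ is of first order and $g_2$ is of second order. Neither has modes with $n=0$, so $g_3$ has mean zero.

Lemma \ref{lemout}(2),(3) gives $\partial_\theta e[g_1]\equiv0$ and $\partial_\theta e[g_2]\equiv0$. For $g'=\Pi_1g'$, part (2) also gives
\[
(g',\varphi[g_3])=(g_3,\varphi[g'])=(\Pi_1g_3,(\Lambda^+)^{-1}g')+(g_3,e[g'])=\tO(\ep^2)\|g'\|_0.
\]
With part (1), this shows that $\partial_\theta\varphi[g_3]\equiv0$. Hence $\partial_\theta\varphi[g^0]\equiv\partial_\theta(\Lambda^+)^{-1}(g_1+g_2)$.

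Since $\bq$ is slow and $|1/\Lambda^+(1,\kappa)-1|\le|\kappa|$, we have $\partial_\theta(\Lambda^+)^{-1}\delta q_r\equiv\delta q_\theta$. By Lemma \ref{lemA2}, commuting $q_z$ with $(\Lambda^+)^{-1}$ in the term coming from $g_2$ costs $\tO(\ep^{1+0.4+0.7})$. Adding the contribution of $U^0$, we obtain
\begin{align*}
\alpha_\theta^+&\equiv1+\tfrac\delta2k_r+2\delta q_\theta+\frac{n^2}{\Lambda^+}h+\tfrac12\delta q_z\,\Xi h_1,\\
\alpha_z^+&=\delta q_z+\tfrac12\Xi h_1+(\text{a function of second order}).
\end{align*}
The fields $U^\pm$ are tangent to the surface, so $|U^\pm|^2=\sum G^{ij}\alpha_i^\pm\alpha_j^\pm$, where $G^{ij}$ is the inverse of the induced metric. By (R), $G^{\theta\theta}\equiv1-2h$, $G^{zz}\equiv1+2\delta k_r$ and $G^{\theta z}\equiv0$. Using (R) again, and Lemma \ref{lemin},
\begin{align*}
\tfrac12|U^+|^2&\equiv\tfrac12+\tfrac\delta2k_r+2\delta q_\theta-h+\frac{n^2}{\Lambda^+}h+\delta q_z\,\Xi h_1,\\
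\tfrac12|U^-|^2&\equiv\tfrac12+\delta k_r-\frac{\kappa^2}{\Lambda^-}h.
\end{align*}
Subtract, and note that $q_\theta=(\bq\times\bt)\cdot\be_r$.
\end{proof}

We now invert the linear part. By Lemma \ref{lemA1}, $\sigma$ vanishes only for $n=\pm1$, at $\kappa=0$ and at two simple zeros $\pm\kappa_*$. Near $\pm\kappa_*$ the term $\delta q_z\Xi$ is not a small perturbation, and we remove it by a phase. Put
\[
c_*=\frac{\Xi_1(\kappa_*)}{\sigma_1'(\kappa_*)},\qquad\beta=-c_*\int_0^{\bar s}q_z\,d\bar s,\qquad Y(\Gamma,V)=\Theta+c_*\int_0^{L_\Gamma}q_z\,d\bar s.
\]
Both $\Xi_1$ and $\sigma_1'$ are odd functions of $\kappa$, so $\Xi_1-c_*\sigma_1'$ vanishes at $0$ and at $\pm\kappa_*$. The nonresonance condition is
\begin{equation}\label{gap}
\dist\big(Y(\Gamma,V)\pm\kappa_*\ell,\,2\pi\Z\big)\ge1\quad\text{for both signs}.
\end{equation}

\begin{proposition}\label{propinv}
Assume \eqref{adm} and \eqref{gap}. Let $f$ be real and $\iota$-invariant, with $\|f\|_*\lesssim\ep^{1.3}$ and $\|\Pi_1f\|_0\lesssim\ep^{1.95}$. Then there are an $\iota$-invariant $h$ as in \eqref{h} and a field $\mathbf f\in\cW^1_\sym$ normal to $\Gamma$ such that
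\[
\sigma h+\delta q_z\,\Xi h_1\equiv f-\mathbf f\cdot\be_r,\qquad\|\mathbf f\|_{\cW^1}\lesssim\ep^{1.2},
\]
and $\mathbf f/\delta$ is slow.
\end{proposition}

\begin{proof}
Let $\sD=-i\partial_z$, and write $\Pi_1f=2\re(e^{i\theta}f_1(z))$. Define
\begin{gather*}
f_2=\chi\Big(\frac{\sD}{\kappa_*+1}\Big)f_1,\qquad f_3=e^{-i\beta}f_2,\qquad\zeta=\frac{1-\chi(\sD/\sqrt\ep)}{\sigma_1(\sD)}f_3,\\
h_1=2\re\big(e^{i(\theta+\beta)}\zeta\big),\qquad h_2=\sigma^{-1}\big(f-2\re(e^{i\theta}f_2)\big),\\
\mathbf f\cdot\be_r=2\re\big(e^{i(\theta+\beta)}\chi(\sD/\sqrt\ep)f_3\big).
\end{gather*}
These operations respect the symmetry $\iota$, because $\beta(-\bar s)=-\beta(\bar s)$ and the symbols are real. By Lemma \ref{lemA1}, $\|h_2\|_{N+1/2}\le C\|f\|_*$. The function $e^{i\beta}$ and its derivative in $\bar s$ are slow. Hence $\|f_3\|_j\lesssim\ep^{1.95}$ for every $j$.

The frequencies of $f_3$ satisfy $\kappa\ell\in Y+2\pi\Z$. By \eqref{gap}, they are at distance at least $1/\ell$ from $\pm\kappa_*$. On those with $|\kappa|\ge\sqrt\ep$, \eqref{sig1} gives
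\[
\sup|\sigma_1|^{-1}\le C\ep^{-1},\qquad\sum|\sigma_1|^{-2}\le C\sum_{j\ge\ep^{-1/2}}(\ep j)^{-4}+C\sum_{j\ge1}(\ep j)^{-2}\le C\ep^{-5/2}.
\]
Thus $\|\zeta\|_j\lesssim\ep^{0.95}$ and $|\zeta|_j\lesssim\ep^{0.7}$ for all $j$, and $h_1$ is of first order.

Since $\partial_z\beta=-c_*\delta q_z$, Lemma \ref{lemA2} gives, in every norm $\|\cdot\|_j$,
\[
(\sigma_1+\delta q_z\Xi_1)(e^{i\beta}\zeta)=e^{i\beta}\big(\sigma_1\zeta+\delta q_z(\Xi_1-c_*\sigma_1')\zeta\big)+\tO(\ep^{1.4+0.95}).
\]
By Lemma \ref{lemA1}, the quotient $(\Xi_1-c_*\sigma_1')/\sigma_1$ is bounded near $\pm\kappa_*$, is $O(|\kappa|^{-3/2})$ near $0$, and grows at most polynomially. The second term on the right is therefore $\tO(\ep^{1-0.75+1.95})=\tO(\ep^{2.2})$. This proves the identity in the statement.

Finally, the $j$-th derivative in $\bar s$ of $\chi(\sD/\sqrt\ep)f_3$ is $\tO(\ep^{1.95-j/2})$ in $L^2(0,L_\Gamma)$. The frame, $e^{i\beta}$ and $d\bar s/ds$ are slow, and so are their first derivatives. Hence $\mathbf f/\delta$ is slow, $\|\mathbf f\|_{H^1}\lesssim\ep^{1.45}$ and $\|\mathbf f\|_{H^2}\lesssim\ep^{0.95}$. We conclude by \eqref{interp}.
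\end{proof}

\section{Proof of Theorem \ref{thm3}}

We solve for the curve and for $f$ at the same time. The derivative of the map $(\Gamma,V)\mapsto\Gamma''-|\Gamma'|V(\Gamma)\times\Gamma'$ at $(\gamma,V_0)$ is
\begin{equation}\label{L}
\cL(\xi,Z)=\xi''-(\gamma'\cdot\xi')\gamma''-(a\be_3\times\xi)\times\gamma'-V_0(\gamma)\times\xi'-Z(\gamma)\times\gamma'.
\end{equation}
By Lemma \ref{lemA3}, $\cL:\cW^3_\sym\times\mathfrak v\to\cW^1_\sym$ has a bounded right inverse. The term $\xi''$ commutes with $\Pi$, so
\[
\|\Pi\cL((1-\Pi)\xi,0)\|_{\cW^1}\le C\|(1-\Pi)\xi\|_{\cW^2}\le C\ep^{0.98}\|\xi\|_{\cW^3}.
\]
A Neumann series then provides uniformly bounded linear maps
\[
\mathcal K:\Pi\cW^1_\sym\to\Pi\cW_\sym^3\times\mathfrak v,\qquad\Pi\cL\mathcal K=\mathrm{Id}.
\]
By Lemma \ref{lemI}, $M\ge\lambda/100$ on the frequencies kept by $\Pi$. For $X\in\Pi\cW^1_\sym$ we put
\begin{equation}\label{param}
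(\xi,Z)=\mathcal KX,\qquad\Gamma=\gamma+\lambda M^{-1}\xi,\qquad V=V_0+Z.
\end{equation}
Define
\[
\mathbf S_\Gamma=|\Gamma'|\big(\mathbf R_\Gamma+2\nabla\psi_\Gamma(\Gamma)\big)\times\Gamma'-\tfrac12\Gamma'',\qquad E_0=(M-\lambda)\gamma''+\mathbf S_\gamma.
\]
The map $\Gamma\mapsto\mathbf S_\Gamma\in\cW^1_\sym$ is bounded and Lipschitz. Since $\gamma$ is smooth, $\|E_0\|_{\cW^1}\le C$. We let $X$ vary in the finite-dimensional ball
\[
\mathcal B_1=\{X\in\Pi\cW^1_\sym:\ \|X-X_0\|_{\cW^1}\le\lambda^{-3/2}\},\qquad X_0=-\lambda^{-1}\Pi E_0.
\]

\begin{lemma}\label{lemgap}
For small $\ep$ there is $\ell=L/\ep+O(1)$, independent of $X$, such that \eqref{adm} and \eqref{gap} hold with $\delta=L_\Gamma/\ell$ for every $X\in\mathcal B_1$.
\end{lemma}

\begin{proof}
Let $Y_0$ be the value of $Y$ at $X_0$; it does not depend on $\delta$. Of two consecutive multiples of $\pi$, one is at distance at least $\pi/2$ from $Y_0+2\pi\Z$. Take $\kappa_*\ell$ to be such a multiple, within $2\pi$ of $\kappa_*L/\ep$. By Lemma \ref{lemI} and \eqref{q}, $Y$ is Lipschitz in $X$ with constant $C\lambda$. So $|Y-Y_0|\le C\lambda^{-1/2}$ on $\mathcal B_1$, which gives \eqref{gap}. Condition \eqref{adm} follows from $\|X\|_{\cW^1}\le C/\lambda$ and $L_\Gamma=L+O(1/\lambda)$.
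\end{proof}

In the variables $(\theta+\Theta z/\ell,z)$, all the tori $\Sigma$ are identified with $\R/2\pi\Z\times\R/\ell\Z$. This identification preserves $\Pi_1$ and $\iota$, and the norms for different $X$ are uniformly equivalent. Using the norms at $X_0$, put
\[
\mathcal B_2=\{f\text{ real and $\iota$-invariant}:\ \|f\|_*\le\ep^{1.3},\ \|\Pi_1f\|_0\le\ep^{1.95}\}.
\]
For $(X,f)\in\mathcal B_1\times\mathcal B_2$, let $h$ and $\mathbf f$ be as constructed in Proposition \ref{propinv}, and let $F$ be given by \eqref{F}. Define the slow field
\[
E=\lambda^{-1}M\Gamma''-|\Gamma'|V(\Gamma)\times\Gamma'+\lambda^{-1}\Big(\mathbf S_\Gamma+\ln\frac\ep\delta\;\Gamma''-|\Gamma'|^2\frac{\mathbf f}\delta\Big)\in\cW^1_\sym.
\]
By Lemma \ref{lemI} and \eqref{q}, the normal part of $\lambda|\Gamma'|^{-2}E$ is $2\bq\times\bt-\frac12\bk-\mathbf f/\delta$. Propositions \ref{propF} and \ref{propinv} therefore give
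\begin{equation}\label{main}
F\equiv f+\delta\lambda|\Gamma'|^{-2}E\cdot\be_r,
\end{equation}
uniformly on $\mathcal B_1\times\mathcal B_2$.

\begin{proposition}\label{propfix}
For small $\ep$, the map
\[
(X,f)\mapsto(X',f')=\big(X-\Pi E,\ \ f-F+\delta\lambda|\Gamma'|^{-2}(\Pi E)\cdot\be_r\big)
\]
has a fixed point in $\mathcal B_1\times\mathcal B_2$.
\end{proposition}

\begin{proof}
By \eqref{param}, $\lambda^{-1}M\Gamma''=\gamma''+\lambda^{-1}(M-\lambda)\gamma''+\xi''$. On the frequencies kept by $\Pi$ we have $|\lambda/M-1|\le C\langle\omega\rangle/\lambda$, so $\|\Gamma-\gamma-\xi\|_{\cW^2}\le C\lambda^{-2}$. The map $|\Gamma'|V(\Gamma)\times\Gamma'$ is smooth from $C^3\times\mathfrak v$ into $C^2$, and its derivative at $(\gamma,V_0)$ is bounded from $\cW^2\times\mathfrak v$ into $\cW^1$. Using also \eqref{adm} and $\|\mathbf f/\delta\|_{\cW^1}\lesssim\ep^{0.2}$, we find
\[
E=\cL(\xi,Z)+\lambda^{-1}E_0+O(\lambda^{-2})\quad\text{in }\cW^1.
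\]
Hence $X'=X_0+O(\lambda^{-2})$ belongs to $\mathcal B_1$.

By \eqref{main}, $f'\equiv-\delta\lambda|\Gamma'|^{-2}((1-\Pi)E)\cdot\be_r$. Since $E$ is slow, for each $j$
\[
\|(\ep\partial_s)^j(1-\Pi)E\|_{L^2(0,L)}\le C\ep^{0.98}\|(\ep\partial_s)^jE'\|_{L^2(0,L)}\lesssim\ep^{0.98}.
\]
Thus $\|f'\|_*\lesssim\ep^{1.4}$ and $\|\Pi_1f'\|_0\lesssim\ep^{1.98}$. As $f'$ is $\iota$-invariant, it belongs to $\mathcal B_2$ for small $\ep$.

Fix $\ep$, and give $\mathcal B_2$ the topology of $H^{N-1}$. Then $\mathcal B_1\times\mathcal B_2$ is compact and convex. The data $\Gamma,\delta,\Theta,\beta$ depend continuously on $X$, with all derivatives. The symbols defining $h$ and $\mathbf f$ are continuous away from $\pm\kappa_*$, and \eqref{gap} holds throughout. So $\mathbf f\in\cW^1$ and $h\in H^{N-1/2}\subset C^3$ depend continuously on $(X,f)$. After pulling back to a fixed domain, elliptic estimates show that the boundary values of $U^\pm$ depend continuously on $(X,f)$ in $C^0$. Hence $X'$ is continuous, and $f'$ is continuous into $L^2$. By interpolation, $f'$ is continuous into $H^{N-1}$. Schauder's fixed point theorem applies.
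\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm3}:}
At the fixed point $\Pi E=0$, and then $F=0$. So $\bv^\pm=\delta^{-1}U^\pm+\cV$ solve \eqref{fb}. We have $h\in H^{N+1/2}$, and $\bv^\pm$ are locally $H^N$ up to the boundary, so the solution is of class $C^{N-2}$. Part (1) follows from \eqref{adm}, and part (2) from $\sup|h|\lesssim\ep^{0.7}$.

In the original variables $\bv^+-\mathbf B_\Gamma=\nabla_x\varphi[g^0]$. By \eqref{trace}, its squared $L^2$ norm on a fundamental domain is
\[
2\pi\ell\delta\;\mathfrak a(\varphi[g^0],\varphi[g^0])\lesssim\|g^0\|_0^2\lesssim\ep^{1.4}.
\]
In $T$ we have $|\bv^-|\le C/\ep$ and $|\mathbf B_\Gamma|\le C/\dist(\cdot,\cC_\Gamma)$. So both fields have $L^1$ norm $O(\ep)$ on one period of $T$. This proves (3). \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\noindent\textbf{Proof of Theorem \ref{thm1}:}
Let $c=2\pi$. In cases (a) and (b) we apply Theorem \ref{thm3} with $m=1$ and $N=l+4$. By its parts (1) and (3), $\curl\bv_\ep(\cdot,0)\to2\pi\boldsymbol\delta_\gamma\bt_\gamma$. At time $\tau/\lambda$ the solution has been moved by $e^{\tau V_\ep/2}$, which tends to $e^{\tau V_0/2}$. This gives \eqref{conv}. The circulation equals that of $\mathbf B_\Gamma$, namely $2\pi$, and (2) holds with $o_\ep=C/\lambda$. If $\gamma$ is closed, then $\cG$ is finite and $\Gamma$ is closed and isotopic to $\gamma$. Moreover $\mathbf B_\Gamma^0=O(|x|^{-2})$ at infinity, so (3) follows.

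In case (d), take the straight tube of radius $\ep$, with the fluid at rest inside and the field of the line vortex outside.

In case (c) we have $c_2=0$ and $c_1^2=1$, and we approximate $\gamma$ by filaments of type (b). Keep $a,b,c_2$ and replace $c_1$ by $(1-1/i)c_1$. The new cubic has a simple root at $0$, a negative root, and a largest root tending to $\varrho_2$. The corresponding solutions $\gamma_{(i)}$ of \eqref{kida}, normalized as in Section 2, converge to $\gamma$ in $C^\infty_{loc}$. They lie in $D$ for large $i$, and their periods $L_i$ tend to infinity.

We check that they are properly embedded. Fix $S>0$ with $|a|\varrho(S)<1/2$. The distance from $\gamma_{(i)}$ to the axis decreases on $[0,L_i/2]$. So for large $i$, \eqref{int} gives $c_1\gamma'_{(i),3}\ge1/2$ outside $[-S,S]+L_i\Z$. It follows that
\begin{equation}\label{height}
c_1\big(\gamma_{(i),3}(s')-\gamma_{(i),3}(s)\big)\ge\tfrac14(s'-s)-3S\quad\text{for }s<s'.
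\end{equation}
Thus $\gamma_{(i)}$ is proper. At a double point, $[s,s']$ would have length at most $12S$ and would meet $[-S,S]+L_i\Z$. After a shift by a multiple of $L_i$, it would lie in $[-13S,13S]$. But $\gamma_{(i)}$ is injective there, being $C^1$-close to $\gamma$.

By \eqref{height} we also have $\boldsymbol\delta_{\gamma_{(i)}}\bt_{\gamma_{(i)}}\to\boldsymbol\delta_\gamma\bt_\gamma$. Apply Theorem \ref{thm3} to $\gamma_{(i)}$. Choose $\ep_i\downarrow0$ so that, for $\ep\le\ep_i$, the left side of part (1) and $\|\bv-\mathbf B_\Gamma\|_{L^1(D\cap\{|x|<i\})}$ are at most $1/i$. For $\ep\in(\ep_{i+1},\ep_i]$ take the solution built on $\gamma_{(i)}$. This family has the required properties. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{thm2}:}
The hypotheses exclude (c) and (d). Apply Theorem \ref{thm3} with the given $m$, and argue as in the first paragraph of the preceding proof. \qed

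\medskip
\noindent\textbf{Proof of Corollary \ref{cor}:}
Ivey and Singer \cite{IS} proved that every torus knot type is realized by the centerline of a smooth closed Kirchhoff elastic rod. Along such a centerline, $\gamma'\times\gamma''$ plus a constant multiple of $\gamma'$ is the restriction of a Killing field \cite{LS}. So the centerline is a closed Kida filament in suitable coordinates, and Theorem \ref{thm1} applies with $D=\R^3$. \qed

\section{Appendix: Some basic estimates}

The first lemma describes the symbols. We write $\Lambda_n^\pm=\Lambda^\pm(n,\cdot)$.

\begin{alemma}\label{lemA1}
\begin{enumerate}
\item For $n\ne0$, $\max\{|n|,c_0|\kappa|\}\le\Lambda^\pm\le|n|+|\kappa|$. Also $\max\{2,|\kappa|\}\le\kappa^2/\Lambda^-_0\le2+|\kappa|$.
\item For $n\ne\pm1$, $\sigma\ge c_0\langle n,\kappa\rangle$.
\item $\sigma_1$ has exactly one positive zero $\kappa_*$. It is simple, and
\begin{equation}\label{sig1}
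|\sigma_1(\kappa)|\ge c_0\frac{\kappa^2}{1+\kappa^2}\big||\kappa|-\kappa_*\big|.
\end{equation}
\item $\sigma_1$, $\Xi_1$ and $1/\Lambda_1^+$ belong to $C^{1,1/2}_{loc}(\R)$. They are smooth for $\kappa\ne0$, and their derivatives grow at most polynomially.
\end{enumerate}
\end{alemma}

\begin{proof}
Let $n\ge0$ and $\kappa>0$. The recurrence relations give
\[
\Lambda_n^+=n+\kappa\frac{K_{n-1}}{K_n},\qquad\Lambda_n^-=n+\kappa\frac{I_{n+1}}{I_n},\qquad\frac{\kappa^2}{\Lambda^-_0}=\kappa\frac{I_0}{I_1}=2+\kappa\frac{I_2}{I_1}.
\]
Moreover $\Lambda^\pm$ is the minimum of $\int(\phi'^2+(n^2r^{-2}+\kappa^2)\phi^2)\,r\,dr$ under the condition $\phi(1)=1$, the integral being over $(1,\infty)$ or $(0,1)$. So it increases with $n$ and with $\kappa$. Part (1) follows, since $K_{n-1}\le K_n$ for $n\ge1$, $I_{n+1}\le I_n$, and $\Lambda_0^\pm/\kappa\to1$ as $\kappa\to\infty$.

For $n=0$, (2) follows from (1). For $n\geq1$ we have $\sigma+1\ge(n^2+\kappa^2)/(n+\kappa)$. This is at least $\max\{0.8n,(n+\kappa)/2\}$, which gives (2) for $n\ge2$.

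Since $\Lambda_1^+=1+\kappa^2/\Lambda_0^+$,
\[
\sigma_1=\frac{\kappa^2\,(\Lambda_0^++\kappa^2-\Lambda_1^-)}{\Lambda_1^-(\Lambda_0^++\kappa^2)}.
\]
The minimizer for $\Lambda_1^-$ satisfies $0\le\phi\le1$, so $d\Lambda_1^-/d(\kappa^2)=\int_0^1\phi^2r\,dr\le\frac12$. Hence $\Lambda_0^++\kappa^2-\Lambda_1^-$ has positive derivative, and it increases from $-1$ to $\infty$. Together with $\sigma_1\ge(\kappa-1)/2$, this proves (3).

Near $0$, $\Lambda_1^-$ is analytic. The functions $\kappa^2K_0$ and $\kappa K_1-1$ have the form $\kappa^2(F_1(\kappa^2)+F_2(\kappa^2)\ln\kappa)$ with $F_1,F_2$ entire. This gives the local regularity in (4). The growth follows from (1) and the Riccati equations $\kappa\,\partial_\kappa\Lambda^\pm=\pm((\Lambda^\pm)^2-n^2-\kappa^2)$.
\end{proof}

The next lemma moves slow factors past these multipliers.

\begin{alemma}\label{lemA2}
Let $\mathfrak m$ be one of $\sigma_1$, $\Xi_1$, $1/\Lambda_1^+$. Let $g$ and $\zeta$ be functions of $z$, each with frequencies in a translate of $\frac{2\pi}\ell\Z$. If $g$ is slow as a function of $\bar s=\delta z$, then for all $j$
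\[
|g|_j\lesssim1,\qquad\|\mathfrak m(g\zeta)-g\,\mathfrak m\zeta\|_j\lesssim\ep^{0.4}\|\zeta\|_{j+C}.
\]
If $\partial_{\bar s}g$ is slow too, then
\[
\|\mathfrak m(g\zeta)-g\,\mathfrak m\zeta-(\sD g)\,\mathfrak m'\zeta\|_j\lesssim\ep^{1.4}\|\zeta\|_{j+C}.
\]
\end{alemma}

\begin{proof}
Write $g=\sum g_\mu e^{i\mu z}$. The numbers $\mu/\delta$ form a progression with step $2\pi/L_\Gamma$, so $\sum\langle\mu/\delta\rangle^{-1.2}\le C$. By the Cauchy--Schwarz inequality and Parseval's identity,
\[
\sum\langle\mu\rangle^j\langle\mu/\delta\rangle^{\nu}|g_\mu|\lesssim1\quad\text{for all }j,
\]
with $\nu=0.4$ under the first hypothesis and $\nu=1.4$ under the second. By Lemma \ref{lemA1}(4),
\begin{align*}
|\mathfrak m(\kappa+\mu)-\mathfrak m(\kappa)|&\le C\langle\kappa\rangle^C\langle\mu\rangle^C|\mu|^{0.4},\\
|\mathfrak m(\kappa+\mu)-\mathfrak m(\kappa)-\mu\mathfrak m'(\kappa)|&\le C\langle\kappa\rangle^C\langle\mu\rangle^C|\mu|^{1.4}.
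\end{align*}
Young's inequality for convolutions completes the proof.
\end{proof}

The last lemma is the nondegeneracy of periodic Kida filaments.

\begin{alemma}\label{lemA3}
In case (b), and in case (a) if $L$ is small, the operator $\cL:\cW_\sym^3\times\mathfrak v\to\cW^1_\sym$ in \eqref{L} has a bounded right inverse.
\end{alemma}

\begin{proof}
The operator is a compact perturbation of $(\xi,Z)\mapsto\xi''-\xi$, so it is Fredholm. It suffices to show that a functional $\eta$ vanishing on its range is zero. We regard $\eta$ as a distribution with the symmetries of $\cW^1_\sym$. It solves the adjoint differential equation, and is therefore analytic. Integrals in $ds$ below are over $(0,L)$.

\emph{Step 1: reduction to a Jacobi field.} Let
\[
\mathcal J\xi=\xi''-(a\be_3\times\xi)\times\gamma'-V_0(\gamma)\times\xi'
\]
be the linearization of \eqref{kida}. It is formally self-adjoint because $\dv V_0=0$. For a scalar function $\phi$, the relation $\mathcal J\gamma'=0$ gives
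\[
\mathcal J(\phi\gamma')=(\phi'\gamma')',\qquad\cL(\phi\gamma',0)=\phi''\gamma'.
\]
Testing with all $L$-periodic $\phi$ such that $\phi(-s)=-\phi(s)$, we get $\eta\cdot\gamma'=0$. Testing with $Z=V_0$ gives $\int\eta\cdot\gamma''\,ds=0$. So $\phi=\int_0^s\eta\cdot\gamma''$ is periodic, and $\xi=\eta+\phi\gamma'$ belongs to $\cW^3_\sym$. The adjoint equation is $\mathcal J\eta+((\eta\cdot\gamma'')\gamma')'=0$. Hence
\begin{equation}\label{jac}
\mathcal J\xi=0,\qquad\gamma'\cdot\xi'=0,\qquad\int\xi\cdot(Z(\gamma)\times\gamma')\,ds=0\quad\text{for all }Z\in\mathfrak v.
\end{equation}
Since $\eta$ is the normal part of $\xi$, it remains to prove that $\xi=0$.

\emph{Step 2: case (a).} In the frame of cylindrical coordinates about the $x_3$-axis, $\xi$ is $L$-periodic, and $\mathcal J$ has constant coefficients with symbol $-\omega^2I+O(\langle\omega\rangle)$. If $L$ is small, $\xi$ must therefore have constant components. By symmetry it is radial. The vectors $Z(\gamma)$ fill the tangent plane of the cylinder containing $\gamma$. So the last condition in \eqref{jac} gives $\xi=0$.

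\emph{Step 3: case (b).} Denote by a dot the variation in the direction $\xi$. The function $\dot w_1=\xi_3'$ has mean zero. So does $\dot w_2$, because $\int\dot w_2\,ds=-2\int\xi\cdot(\be_3\times\gamma')\,ds$. Let $\mu$ be the mean of $\dot\varrho$, and put $y=\dot\varrho-\mu$. Linearizing \eqref{int}, which is allowed since $\gamma'\cdot\xi'=0$, we obtain
\[
\dot w_1=-\tfrac a2y,\qquad\dot w_2=\tfrac b2y,\qquad\varrho'y'=2p'(\varrho)y+2\mu(1-w_1^2).
\]
The analytic function $y$ is symmetric about $s=0$ and $s=L/2$, where $\varrho''\neq0$. Hence $y=G(\varrho)$ with $G$ holomorphic near $[\varrho_1,\varrho_2]$, and the last equation becomes
\begin{equation}\label{G}
\frac{d}{d\varrho}\Big(\frac G{\sqrt p}\Big)=\frac{\mu\,(1-w_1^2)}{2p^{3/2}}.
\end{equation}
Here $\sqrt p$ is a holomorphic branch in the complex plane cut along $(-\infty,\varrho_3]$ and $[\varrho_1,\varrho_2]$.

Integrate on a small loop around $[\varrho_1,\varrho_2]$. The condition $\int y\,ds=0$ says that $\oint Gp^{-1/2}d\varrho=0$. Multiplying \eqref{G} by $\varrho-\varrho_3$ and integrating by parts, we get
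\[
\mu\oint\frac{(\varrho-\varrho_3)(1-w_1^2)}{p^{3/2}}\,d\varrho=0.
\]
The integrand is $O(|\varrho|^{-3/2})$ at infinity and $O(|\varrho-\varrho_3|^{-1/2})$ at $\varrho_3$. So the loop can be moved onto the other cut, and the integral equals $\pm2$ times the real integral over $(-\infty,\varrho_3)$. On that interval $\varrho<0$ and $\varrho(1-w_1^2)\ge p>0$, so the integrand has a strict sign. Therefore $\mu=0$.

Now \eqref{G} shows that $G$ is a constant multiple of $\sqrt p$. Since $G$ is holomorphic at $\varrho_2$, it vanishes. Thus $\dot\varrho=\dot w_1=\dot w_2=0$. Near $s=0$ the variations of the height and of the polar angle of $\gamma$ are then constant, and they vanish at $s=0$ by symmetry. So $\xi=0$ near $s=0$, and hence everywhere.
\end{proof}

\end{document}
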